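\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}\newcommand{\cG}{\mathcal G}
\newcommand{\fh}{\mathfrak h}\newcommand{\sG}{\mathsf G}
\newcommand{\eps}{\varepsilon}\newcommand{\one}{\mathbf 1}
\newcommand{\ud}{\,\mathrm d}\newcommand{\db}{\,\bar{\mathrm d}}
\newcommand{\dG}{\mathrm d\Gamma}
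\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\ev}[1]{\langle #1\rangle}
\newcommand{\ring}{\mathrm{ring}}\newcommand{\ex}{\mathrm{ex}}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\re}{Re}
\allowdisplaybreaks

\title[Pressure of a dense electron gas]{Pressure of a dense electron gas:\\
The ring formula and Gell-Mann's specific heat}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the correlation part of the pressure of the three-dimensional electron gas
at high density, in the thermodynamic limit. It is given by the ring sum of Montroll
and Ward and the second order exchange term, uniformly for temperatures ranging from
far below the plasma frequency up to the Fermi temperature. At the lower end of this
range we determine the effect of the interaction on the $T^2$-term of the pressure.
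It agrees with Gell-Mann's 1957 formula for the specific heat, including the constant
next to the logarithm.
\end{abstract}

\maketitle

\section{Introduction}

The electron gas in a uniform neutralizing background (jellium) is the simplest model
of a metal. At high density $\rho$ it is weakly coupled, and one asks for the
corrections to the thermodynamics of the ideal Fermi gas. The first correction is the
exchange term, of order $\rho^{4/3}$. Beyond it perturbation theory diverges, because
the Coulomb potential has long range. The most divergent terms, the ring diagrams, were
summed by Gell-Mann and Brueckner \cite{GB57} at zero temperature and by Montroll and
Ward \cite{MW58} at positive temperature.

The resummation changes the low temperature behaviour qualitatively. Exchange alone
produces a logarithmic anomaly in the specific heat \cite{Bar36}. Gell-Mann
\cite{Gel57} predicted that screening removes it, so that the specific heat $c$ is
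linear in the temperature $T$, with
\begin{equation}\label{eq.GM}
\frac{c}{c_0}=1+\frac{a r_s}{2\pi}\Bigl(\log\frac{a r_s}{\pi}+2+o(1)\Bigr)
\qquad\text{as } r_s\to0,\qquad a=\Bigl(\frac4{9\pi}\Bigr)^{1/3}.
\end{equation}
Here $c_0$ is the specific heat of the ideal gas and $r_s\propto\rho^{-1/3}$ is the
Wigner--Seitz radius. In Landau's theory, \eqref{eq.GM} is the effective mass of the
quasi-particles.

On the rigorous side, Lieb and Narnhofer \cite{LN75} constructed the thermodynamic
limit of jellium. The exchange term was derived by Graf and Solovej \cite{GS94} at
$T=0$ and by Seiringer \cite{Sei06} for $T\sim\rho^{2/3}$, with errors much larger
than the ring term. The correlation energy of the ground state is known in a mean-field
regime on a fixed torus \cite{BNPSS21,BPSS23}, also for the Coulomb potential
\cite{CHN23,CHN24}. In the thermodynamic limit, an upper bound on it was recently
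proved for smooth interactions \cite{BLPS26}. We are not aware of an earlier rigorous
result on \eqref{eq.GM}.

We prove the Montroll--Ward formula for the Coulomb potential in the thermodynamic
limit, with matching upper and lower bounds. Our temperature range contains the
crossover at the plasma frequency, where screening changes from classical to quantum
mechanical. Below the crossover we obtain \eqref{eq.GM} in integrated form.

The proof builds on the method by which Lauritsen and Seiringer \cite{LS24}, following
\cite{Sei06}, bound the pressure of a dilute Fermi gas. They use the relative entropy
with respect to the free Gibbs state to remove high momenta, and then distribute this
relative entropy over small independent regions, in which perturbation theory applies.
Their decoupling has an additive cost, which grows as the temperature decreases. We
decouple in a way that only changes the coupling constant by a factor close to $1$,
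and which can be reversed to produce a trial state. We then evaluate the local problem
to all orders in the ring diagrams.

\subsection{Precise statement of results}
We take $\hbar=2m=k_B=1$ and $\beta=1/T$. Let $\T_L$ be the torus of side $L$ and
$\Z_L=\frac{2\pi}L\Z^3$. On the fermionic Fock space over $L^2(\T_L;\mathbb C^2)$
define, for an even function $u$ on $\Z_L$,
\[
\cV[u]=\frac1{2L^3}\sum_{k,p,q\in\Z_L}\sum_{s,s'}u(k)\,
a^*_{p+k,s}a^*_{q-k,s'}a_{q,s'}a_{p,s}.
\]
From now on we suppress spin indices. The Hamiltonian and the pressure are
\[
\cH=\dG(p^2-\mu)+\cV[v],\qquad \psi_L=\frac{T}{L^3}\log\Tr e^{-\beta\cH},
\]
where $v(k)=4\pi e^2/k^2$ for $k\ne0$. The choice $v(0)=0$ accounts for the
background. We write $\psi$ for any limit point of $\psi_L$ as $L\to\infty$.

We parametrize $\mu>0$ by $\mu=k_F^2-e^2k_F/\pi$ and put
$\lambda=4\pi e^2/k_F$. At the density $\rho_F=k_F^3/3\pi^2$ one has
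$\lambda=8\pi a r_s$. By scaling we may and will assume that $k_F=1$. Then
\[
v(k)=\frac{\lambda}{k^2},\qquad \mu=1-\sigma,\qquad \sigma=\frac\lambda{4\pi^2}.
\]
The Fermi temperature is $1$, the plasma frequency is of order $\lambda^{1/2}$, and
high density means small $\lambda$.

\begin{defn}\label{def.terms}
Let $h_p=p^2-1$, $n_p=(1+e^{\beta h_p})^{-1}$ and $\db p=(2\pi)^{-3}\ud p$. Put
\[
\psi_0=2T\int\log(1+e^{-\beta h_p})\db p,\qquad \rho_0=2\int n_p\db p,\qquad
\psi_{\mathrm x}=\iint v(p-q)n_pn_q\db p\db q .
\]
With $F(x)=x-\log(1+x)$, the Lindhard function and the ring sum are
\[
\Pi(k,\nu)=2\int\frac{(n_p-n_{p+k})(h_{p+k}-h_p)}{(h_{p+k}-h_p)^2+\nu^2}\db p,\qquad
\psi_\ring=\frac T2\sum_{\nu\in2\pi T\Z}\int F\bigl(v(k)\Pi(k,\nu)\bigr)\db k.
\]
The second order exchange energy is
\[
e_\ex=\iiint \frac{v(k)v(l)}{-2k\cdot l}\,
\one\bigl(|p|,|p+k+l|<1<|p+k|,|p+l|\bigr)\db p\db k\db l .
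\]
At $T=0$ we use $n_p=\one(|p|<1)$ and replace $T\sum_\nu$ by $\int\ud\nu/2\pi$.
\end{defn}

The quantity $e_\ex$ is a constant times $\lambda^2$. It was evaluated in closed form
in \cite{OMS66}. Our main result is the following.

\begin{thm}\label{thm.main}
There are $\delta,C>0$ such that, for $\lambda$ sufficiently small and
$\lambda^{1/2+\delta}\le T\le1$,
\begin{equation}\label{eq.main}
\bigl|\psi-(\psi_0-\sigma\rho_0+\psi_{\mathrm x}+\psi_\ring-e_\ex)\bigr|
\le C\lambda^{3\delta}\bigl(\lambda^2+T\lambda^{3/2}\bigr).
\end{equation}
\end{thm}

For $T\sim1$ the ring sum is of Debye--H\"uckel type and has size $\lambda^{3/2}$.
For $T\lesssim\lambda^{1/2}$ it has size $\lambda^2|\log\lambda|$, and the error in
\eqref{eq.main} is $o(\lambda^2)$. Let $\psi_*$ be the value of
$\psi_0-\sigma\rho_0+\psi_{\mathrm x}+\psi_\ring-e_\ex$ at $T=0$. It depends only on
$\lambda$.

\begin{thm}[Gell-Mann's formula]\label{thm.GM}
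For $\lambda$ sufficiently small and $\lambda^{1/2+\delta}\le T\le\lambda^{1/2}$,
\begin{equation}\label{eq.lowT}
\psi=\psi_*+\frac{T^2}{12}\Bigl[1+\frac{\lambda}{16\pi^2}
\Bigl(\log\frac{\lambda}{8\pi^2}+2+O\bigl(\lambda^\delta+T\lambda^{-1/2}\bigr)\Bigr)\Bigr].
\end{equation}
\end{thm}

\begin{remark}[Specific heat]
The specific heat at fixed $\mu$ is $c=T\partial_T^2\psi_L$, and the ideal gas at
density $\rho_F$ has $c_0/T=1/6+O(T^2)$. Average $c/T$ against a smooth bump supported
in $(T_0,2T_0)$, with $\lambda^{1/2+\delta}\le T_0\ll\lambda^{1/2}$. After two
integrations by parts, \eqref{eq.lowT} gives \eqref{eq.GM} for this average.

The true density $\partial_\mu\psi_L$ is $\rho_F(1+o(\lambda))$ for large $L$, so it
does not matter at which of the two densities $c_0$ is taken. Indeed, restoring $k_F$
and using $0\le xF'(x)\le2F(x)$ one finds
$\partial_\mu\psi_*=\rho_F+O(\lambda^2|\log\lambda|)$. The claim follows from
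convexity in $\mu$, since the error in \eqref{eq.lowT} is $o(\lambda^2)$ and
$T^2=o(\lambda)$.
\end{remark}

\begin{remark}[Limitations]
We obtain \eqref{eq.GM} only in this averaged sense, and our exponent $\delta$ is
small. We make no claim for $T<\lambda^{1/2+\delta}$. Some lower bound on $T$ is
expected to be necessary in \eqref{eq.GM}, because of the superconducting instability
of Kohn and Luttinger \cite{KL65}, but it should be far smaller than ours.
\end{remark}

\section{Overview of the proof}

\subsection{Variational formulation}
A \emph{state} is a density matrix on Fock space that commutes with the particle number
$\cN$. Let $\Gamma_0$ be the Gibbs state of $\cH_0=\dG(h)$ and let
$S(\Gamma,\Gamma_0)=\Tr\Gamma(\log\Gamma-\log\Gamma_0)$.

\begin{notation}
Colons denote Wick ordering with respect to the free Gibbs state of the system under
consideration. In particular $\wick{\dG(w)}=\dG(w)-\tr wn$, and for self-adjoint $w$
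\begin{equation}\label{eq.wick}
\bigl(\wick{\dG(w)}\bigr)^2=\wick{\dG(w)^2}+\wick{\dG\bigl(w(1-2n)w\bigr)}+\tr wnw(1-n).
\end{equation}
\end{notation}

Let $\Sigma(p)=L^{-3}\sum_kv(k)n_{p-k}$. Since $v(0)=0$, we have
$\cV[v]=\ev{\cV[v]}_{\Gamma_0}-\wick{\dG(\Sigma)}+\wick{\cV[v]}$. The Gibbs variational
principle therefore gives
\begin{equation}\label{eq.var}
\psi_L=\psi_0-\sigma\rho_0+\psi_{\mathrm x}-f_L+o(1)\qquad\text{as }L\to\infty,
\end{equation}
where
\begin{equation}\label{eq.fL}
f_L=L^{-3}\inf_\Gamma\Bigl\{TS(\Gamma,\Gamma_0)
+\bigl\langle\wick{\dG(\sigma-\Sigma)}+\wick{\cV[v]}\bigr\rangle_\Gamma\Bigr\}.
\end{equation}

\subsection{Cut-offs and the small box}
For a small absolute constant $\alpha>0$ let
\[
\eps=\lambda^\alpha,\qquad\eta=\eps\lambda^{1/2},\qquad\cE=\lambda^2+T\lambda^{3/2}.
\]
We assume throughout that $\eta\le T\le1$, that $\lambda$ is small depending on
$\alpha$, and that $L$ is large depending on $\lambda$ and $T$.

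\begin{notation}
We write $x\preceq y$ if $x\le\eps^{-C}y$ with $C$ independent of $\alpha$. Finitely
many such constants occur, and we fix $\alpha\le10^{-3}$ so that
$\eps^{-C}\le\lambda^{-1/1000}$ for all of them. A term is $O(\lambda^\infty)$ if it is
$O(\lambda^r)$ for every $r$, uniformly in $T$ and $L$. For a function $u$ on a
momentum lattice, $\|u\|_1$ is $\sum_k|u(k)|$ divided by the volume of the torus.
\end{notation}

\begin{defn}
A \emph{small box} is a torus $\T_\ell$ together with a cut-off $\Lambda$, where
\[
\eps^{-8}\lambda^{-1/2}\le\ell\le2\eps^{-8}\lambda^{-1/2},\qquad
\eps^{-2}\le\Lambda\le3\eps^{-2}.
\]
Its one-particle space $\fh_{\ell,\Lambda}$ is spanned by the plane waves with
$p\in\Z_\ell$, $|p|\le\Lambda$. On the Fock space over $\fh_{\ell,\Lambda}$ let
$\omega_0$ be the Gibbs state of $\dG(h)$, let $\cV_\ell[u]$ be the analogue of
$\cV[u]$, and put
\[
f_\ell[u]=\ell^{-3}\min_\omega\bigl\{TS(\omega,\omega_0)
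+\ev{\wick{\cV_\ell[u]}}_\omega\bigr\}\le0 .
\]
Only the values of $u$ for $|k|\le2\Lambda$ matter. An even function $u$ is
\emph{admissible} if, for these $k$,
\begin{equation}\label{eq.adm}
0\le u(k)\le\frac{\eps^{-20}\lambda}{k^2+\lambda},
\end{equation}
and if moreover $|u(k)/v(k)-1|\le C\eps$ whenever $\lambda^{1/4}\le|k|\le2\Lambda$.
\end{defn}

\subsection{Implementation}
The first two propositions compare the large system with a small box. Let
$v_\eta=v\one(|k|\ge\eta)$.

\begin{prop}\label{prop.glue}
There are a small box and an admissible $u\ge(1-C\eps)v_\eta$ such that
$f_L\le f_\ell[u]+C\eps\cE$.
\end{prop}

\begin{prop}\label{prop.cut}
There are a small box and an admissible $u\le(1+C\eps)v_\eta$ such that
$f_L\ge f_\ell[u]-C\eps\cE$.
\end{prop}

To describe $f_\ell[u]$, let $G(t,p)=e^{th_p}n_p$ for $0\le t\le\beta$ and
\begin{align*}
\Theta_\ell(k,t)&=\frac2{\ell^3}\sum_pG(t,p)G(\beta-t,p+k),\qquad
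\Pi_\ell(k,\nu)=\int_0^\beta e^{i\nu t}\Theta_\ell(k,t)\ud t,\\
I(p,k,l)&=\int_0^{\beta/2}G(t,p)G(t,p+k+l)G(\beta-t,p+k)G(\beta-t,p+l)\ud t,\\
R_\ell[u]&=\frac T{2\ell^3}\sum_k\sum_{\nu\in2\pi T\Z}F\bigl(u(k)\Pi_\ell(k,\nu)\bigr),
\qquad e_\ell[u]=\frac1{\ell^9}\sum_{p,k,l}u(k)u(l)I(p,k,l).
\end{align*}
Momenta are summed over $\Z_\ell$, subject to all momentum arguments of $G$ having
length at most $\Lambda$.

\begin{prop}\label{prop.box}
For admissible $u$ we have $f_\ell[u]=-R_\ell[u]+e_\ell[u]+O(T\ell^{-3})$.
\end{prop}

\begin{prop}\label{prop.sums}
We have $\psi_\ring\le C|\log\lambda|\cE$ and
$|R_\ell[v_\eta]-\psi_\ring|\le C\eps|\log\lambda|\cE$. For admissible $u$ we have
$|e_\ell[u]-e_\ex|\le C\eps\cE$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm.main}]
On $[0,\infty)$ the function $F$ is increasing, and $F(cx)\le c^2F(x)$ for $c\ge1$.
Also $T\ell^{-3}\le\eps\cE$. The four propositions thus give
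$|f_L+\psi_\ring-e_\ex|\le C\eps|\log\lambda|\cE$. By \eqref{eq.var} the theorem holds
with $\delta=\alpha/4$.
\end{proof}

\subsubsection*{Structure of the paper:}
Section \ref{sec.prel} collects bounds on the free gas and on the relative entropy.
Propositions \ref{prop.glue} and \ref{prop.cut} are proved in Section \ref{sec.loc},
and Proposition \ref{prop.box} in Section \ref{sec.box}. In Section \ref{sec.lowT} we
deduce Theorem \ref{thm.GM}. Appendix \ref{sec.sums} contains the proof of
Proposition \ref{prop.sums}.

\section{Preliminaries}\label{sec.prel}

\subsection{The free gas}
Let $\Theta(k,t)=2\int G(t,p)G(\beta-t,p+k)\db p$. For $\nu\in2\pi T\Z$,
\[
\int_0^\beta e^{i\nu t}G(t,p)G(\beta-t,p+k)\ud t=\frac{n_p-n_{p+k}}{h_{p+k}-h_p-i\nu}.
\]
The imaginary part is odd under $p\to-p-k$. Hence the $\Pi(k,\nu)$ are the Fourier
coefficients of $\Theta(k,\cdot)$, and $\Pi_\ell\ge0$. We write $n(y)$ for $n_p$ at
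$|p|=y$, and $k$ for $|k|$ where no confusion can arise.

\begin{lemma}
For $k\neq 0$ we have
\begin{equation}\label{eq.lind}
\Pi(k,\nu)=\frac1{2\pi^2}\int_0^\infty\frac{\bar n_k(z)\,z^2}{z^2+(\nu/2k)^2}\ud z,
\qquad \bar n_k(z)=\frac1{kz}\int_{|z-k/2|}^{z+k/2}n(y)y\ud y .
\end{equation}
In particular $0\le\Pi\le C$, and $\Pi$ decreases in $|\nu|$. Moreover
\begin{equation}\label{eq.Theta}
T\sum_\nu\Pi(k,\nu)=\Theta(k,0)\le C\min\{T+k,1\},\qquad
\int_0^\beta\Theta(k,t)^2\ud t\le C\min\{T+k,1\}.
\end{equation}
\end{lemma}

\begin{proof}
Shift $p$ by $-k/2$, call $z$ its component along $k$, and integrate over the other two
components. This gives \eqref{eq.lind}. The number $\bar n_k(z)$ is an average of $n$,
so
\begin{equation}\label{eq.sandwich}
n(z+k/2)\le\bar n_k(z)\le n(|z-k/2|).
\end{equation}
Hence $\Pi\le C$. The bound on $\Theta(k,0)$ follows from $\Theta(k,0)\le\rho_0$, from
$n_p(1-n_{p+k})\le n_p(1-n_p)+|n_p-n_{p+k}|$ and from $\int|\nabla n|\le C$. The last
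bound then follows from Parseval's identity.
\end{proof}

We have $|\nabla_p\log G(t,p)|\le2\beta|p|$ and $\beta\Lambda/\ell\le3\eps^5$. Thus,
for $|p|\le C\Lambda$ and $|p-p'|\le C/\ell$,
\begin{equation}\label{eq.loglip}
G(t,p')=(1+O(\eps^5))G(t,p),\qquad\text{and hence}\qquad\Theta_\ell\le2\Theta .
\end{equation}
In the same way, comparison with an integral gives
\begin{equation}\label{eq.sumh}
\ell^{-3}\sum_{|p|\le\Lambda}(T+|h_p|)^{-1}\le C(\Lambda+|\log\lambda|)\le C\Lambda.
\end{equation}

\subsection{Relative entropy}
Let $K=|\log\lambda|$ and $\cK=\dG(p^2\one(|p|>K))$. The second bound below is a
version of \cite[Lemma 3.3]{LS24}.

\begin{lemma}
Let $\Gamma$ be a state and $a(p)$ a real function with $\beta|a|\le\eps$. Then
\begin{align}
|\ev{\wick{\dG(a)}}_\Gamma|&\le\eps TS(\Gamma,\Gamma_0)
+C\eps^{-1}\beta\sum_pa(p)^2n_p(1-n_p),\label{eq.onebody}\\
\ev{\cK}_\Gamma&\le2TS(\Gamma,\Gamma_0)+O(\lambda^\infty)L^3.\label{eq.K}
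\end{align}
The bound \eqref{eq.onebody} also holds in a small box. If
$|a(p)|\le C\lambda^{3/2}+C\lambda\one(|p|>K)$, then
\begin{equation}\label{eq.fock}
|\ev{\wick{\dG(\sigma-\Sigma+a)}}_\Gamma|\le\eps TS(\Gamma,\Gamma_0)+\eps\cE L^3.
\end{equation}
\end{lemma}

\begin{proof}
The variational principle says that
\[
TS(\Gamma,\Gamma_0)+\ev{\dG(b)}_\Gamma\ge-2T\sum_p
\log\frac{1+e^{-\beta(h_p+b(p))}}{1+e^{-\beta h_p}}.
\]
For \eqref{eq.onebody} take $b=\pm a/\eps$ and expand to second order. For
\eqref{eq.K} take $b=-\frac12p^2\one(|p|>K)$.

As $L\to\infty$, $\Sigma$ tends uniformly to $\int v(k)n_{p-k}\db k$. This integral
equals $\sigma$ if $T=0$ and $|p|=1$. Since $k^{-2}\in L^{4/3}+L^\infty$, H\"older's
inequality gives $|\Sigma(p)-\sigma|\le C\lambda\min\{T+|h_p|,1\}^{1/4}$. For
$\sigma-\Sigma+a$ the last term of \eqref{eq.onebody} is therefore at most
$C\eps^{-1}\lambda^2T^{1/2}L^3$. Since $\lambda^2T^{1/2}\le\lambda^{1/4}\cE$, we obtain
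\eqref{eq.fock}.
\end{proof}

\section{Localizing the relative entropy}\label{sec.loc}

\subsection{Quasi-free maps}
We transfer states from one system to another by quasi-free completely positive maps
\cite{Eva79}. The point of the next lemma is that, after a slight damping, a map which
nearly conserves the energy can be made to preserve the free Gibbs state exactly.

\begin{lemma}\label{lem.channel}
For $i=1,2$ let $h_i$ be a self-adjoint operator on a finite-dimensional space $\fh_i$,
and let $\Gamma_i^0$ be the Gibbs state of $\dG(h_i)$. Let $J:\fh_1\to\fh_2$ be a
contraction whose matrix elements between eigenvectors vanish unless the eigenvalues
differ by at most $sT$. Put $\theta=e^{-s/2}$. Then for every state $\Gamma_1$ over
$\fh_1$ there is a state $\Gamma_2$ over $\fh_2$ such that
$S(\Gamma_2,\Gamma_2^0)\le S(\Gamma_1,\Gamma_1^0)$ and
\[
\bigl\langle\wick{a^\#(f_1)\cdots a^\#(f_r)}\bigr\rangle_{\Gamma_2}
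=\theta^r\bigl\langle\wick{a^\#(J^*f_1)\cdots a^\#(J^*f_r)}\bigr\rangle_{\Gamma_1}
\qquad\text{for all }f_1,\dots,f_r\in\fh_2.
\]
\end{lemma}

\begin{proof}
Let $n_i=(1+e^{\beta h_i})^{-1}$. The function $z\mapsto n_2^{-z}Jn_1^z$ is a finite
combination of exponentials $e^{cz}$ with $c\in[-s,s]$. Its norm is at most $1$ on the
imaginary axis, hence at most $e^{s/2}$ at $z=1/2$ by Phragm\'en--Lindel\"of. The same
holds with $1-n_i$ in place of $n_i$. Thus
\[
\theta^2Jn_1J^*\le n_2,\qquad\theta^2J(1-n_1)J^*\le1-n_2 .
\]
With $W=(1-\theta^2JJ^*)^{1/2}$ this says $0\le n_2-\theta^2Jn_1J^*\le W^2$. Hence
$n_2=\theta^2Jn_1J^*+Wn_3W$ for some $0\le n_3\le1$. Let $\Gamma_3^0$ be the quasi-free
state with one-particle density matrix $n_3$. Define $\Gamma_2$ by restricting
$\Gamma_1\otimes\Gamma_3^0$ along the isometry $f\mapsto\theta J^*f\oplus Wf$.

This operation sends $\Gamma_1^0$ to $\Gamma_2^0$, so the entropy bound is the
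monotonicity of the relative entropy under restrictions \cite{OP04}. The identity holds
because non-constant Wick monomials have zero expectation in $\Gamma_3^0$.
\end{proof}

\subsection{The localization map}
Choose $\ell$ so that $L/\ell$ is an integer, and divide $\T_L$ into cubes $\Omega_j$
of side $\ell$. Put
\[
d_1=\eps^{-5}\lambda^{-1/2},\qquad d_2=\eps^{-6}\lambda^{-1/2}.
\]
Fix a Schwartz function $\varphi\ge0$ with $\int\varphi=1$ and $\hat\varphi$ supported
in the unit ball. Let $\chi_j$ be the convolution, on $\T_L$, of
$d_1^{-3}\varphi(\cdot/d_1)$ with the indicator function of the cube of side
$\ell-2d_2$ concentric with $\Omega_j$. Then $\chi_j\ge0$, $\sum_j\chi_j\le1$, and
$\hat\chi_j$ is supported in $|k|\le1/d_1$. For every $r$,
\begin{equation}\label{eq.tail}
\chi_j(x)\le C_r\eps^r\bigl(1+\dist(x,\Omega_j)/d_2\bigr)^{-r}
\qquad\text{for }x\notin\Omega_j .
\end{equation}

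Regard functions on $\T_\ell$ as $\ell$-periodic functions on $\T_L$, and define
\[
J:\bigoplus_jL^2(\T_\ell)\to L^2(\T_L),\qquad J(f_j)_j=\sum_j\chi_jf_j .
\]
This is a contraction, because $|\sum\chi_jf_j|^2\le\sum\chi_j|f_j|^2$ and
$\int_{\T_L}\chi_j|f_j|^2=\int_{\Omega_j}(\sum_i\chi_i)|f_j|^2$. It changes momenta by
at most $1/d_1$. On momenta $|p|\le3\eps^{-2}+1$ it therefore changes $\beta h$ by at
most $8\eps^2$. So Lemma \ref{lem.channel} applies to the restrictions of both $J$ and
$J^*$ to such momenta, with $\theta=e^{-4\eps^2}$.

Let $g(z)=\ell^{-3}\int\chi_0(x)^2\chi_0(x+z)^2\ud x$. Then
$\hat g=\ell^{-3}|\widehat{\chi_0^2}|^2\ge0$ is supported in $|k|\le2/d_1=2\eps^4\eta$,
and
\begin{equation}\label{eq.g1}
L^{-3}\sum_{k\in\Z_L}\hat g(k)=g(0)=1+O(\eps^2).
\end{equation}
By Poisson summation, \eqref{eq.tail} and $\nabla g(0)=0$, we have for $k\in\Z_L$
\begin{equation}\label{eq.g2}
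\ell^{-3}\sum_{k'\in\Z_\ell}\hat g(k-k')=g(0)+O(\lambda^\infty),\qquad
\ell^{-3}\sum_{k'\in\Z_\ell}(k-k')\hat g(k-k')=O(\lambda^\infty).
\end{equation}

\subsection{The trial state}

\begin{proof}[Proof of Proposition \ref{prop.glue}]
Take $\Lambda=\eps^{-2}$ and define on $\Z_\ell$
\[
\tilde v(k)=\theta^4L^{-3}\sum_{k'\in\Z_L}v(k')\hat g(k-k'),\qquad
u=\frac{\tilde v+\lambda\ell^2\one(k=0)}{1+2\eps}.
\]
By \eqref{eq.g1}, $\tilde v=(1+O(\eps^2))v$ for $|k|\ge\eta$. Using $\hat g\le\ell^3$
for $|k'|\le1/\ell$ and \eqref{eq.g1} for the other $k'$, we get
$\tilde v\le C\lambda\ell^2\le C\eps^{-16}$ everywhere. Hence $u$ is admissible and
$u\ge(1-C\eps)v_\eta$.

Let $\omega$ be the minimizer for $f_\ell[u]$. It is translation invariant. Apply
Lemma \ref{lem.channel} to $\bigotimes_j\omega$ and
$J:\bigoplus_j\fh_{\ell,\Lambda}\to\fh_{L,\Lambda+1}$, and put the remaining modes in
the free Gibbs state. The resulting state $\Gamma$ satisfies
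$S(\Gamma,\Gamma_0)\le(L/\ell)^3S(\omega,\omega_0)$.

We have $\wick{\cV[v]}=\frac12\iint\check v(x-y)\wick{a_x^*a_xa_y^*a_y}$, where the
periodic Coulomb potential obeys $|\check v(x)|\le C\lambda/|x|$. To compute the
expectation in $\Gamma$ we replace $a_x$ by $\theta\sum_j\chi_j(x)a_x^{(j)}$, where
$a^{(j)}$ is the field of the $j$'th box. Each box must receive as many creation as
annihilation operators. This leaves three types of terms.

\begin{enumerate}
\item All four fields are in one box. These terms sum to
$(L/\ell)^3\ev{\wick{\cV_\ell[\tilde v]}}_\omega$.

\item Two boxes $i\ne j$ each receive one field at $x$ and one at $y$. Since
$\|a_x^{(j)}\|^2\le C\Lambda^3$ and $|\check v|*\chi_i\le C\lambda\ell^2$, these terms
are bounded by $C\Lambda^6\lambda\ell^2\sum_{i\ne j}\int\chi_i\chi_j$. By
\eqref{eq.tail} this is $O(\lambda^\infty)L^3$.

\item One box receives both fields at $x$, and another both fields at $y$. With
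$\varrho=\ell^{-3}\ev{\wick\cN}_\omega$ these terms sum to
$\frac12\theta^4\varrho^2\sum_{i\ne j}\ev{\chi_i^2,\check v*\chi_j^2}$. We may add the
non-negative terms $i=j$. The function $\sum_j\chi_j^2\le1$ is $\ell$-periodic, so the
result is at most $\frac12\lambda\ell^2\varrho^2L^3$.
\end{enumerate}

We bound the last quantity, per box, using \eqref{eq.wick} with $w=1$, the estimate
$\tr n(1-n)\le CT\ell^3$, and \eqref{eq.onebody}:
\[
\tfrac12\lambda\ell^5\varrho^2\le\frac\lambda{2\ell}\ev{(\wick\cN)^2}_\omega
\le\bigl\langle\wick{\cV_\ell[\lambda\ell^2\one(k=0)]}\bigr\rangle_\omega
+\eps TS(\omega,\omega_0)+\eps\cE\ell^3 .
\]
Inserting $\Gamma$ in \eqref{eq.fL} and using \eqref{eq.fock}, we find
$f_L\le(1+2\eps)f_\ell[u]+C\eps\cE$. Since $f_\ell[u]\le0$, the claim follows.
\end{proof}

\subsection{Removing high momenta}
For the opposite bound we first need bounded fields. Let $Y_m(k)=\lambda/(k^2+m^2)$
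for $k\ne0$ and $Y_m(0)=0$. Let $P$ be the projection onto $|p|\le\Lambda$, let
$Q=1-P$, and write $a_x=c_x+b_x$ accordingly. Let $\cV^P[u]$ be $\cV[u]$ with all four
momenta restricted to $|p|\le\Lambda$. If $u\ge0$, completing the square in the density
gives
\begin{equation}\label{eq.onsager}
\cV[u]\ge-\tfrac12\|u\|_1\cN,\qquad\cV^P[u]\ge-\tfrac12\|u\|_1\cN .
\end{equation}

The Yukawa potential is positive in configuration space. So on $N$-particle states
\[
\cV[v]=\cV[v-Y_m]+\cV[Y_m]\ge-C\lambda mN-\frac{\lambda N^2}{2m^2L^3}.
\]
With $m=N^{1/3}/L$ this is at least $-C\lambda N^{4/3}/L$, whereas the kinetic energy
is at least $C^{-1}N^{5/3}/L^2$ for large $N$. It follows that, for a suitable constant
$C_1$, the sectors $N>C_1L^3$ contribute at most $1$ to $\Tr e^{-\beta\cH}$. The vacuum
contributes $1$. Up to an error $O(L^{-3})$, we may thus restrict \eqref{eq.fL} to
translation invariant states of finite kinetic energy supported in $\cN\le C_1L^3$.

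\begin{lemma}\label{lem.UV}
For every such state $\Gamma$ there is a $\Lambda\in[\eps^{-2},2\eps^{-2}]$ with
\[
\ev{\cV[Y_\eta]}_\Gamma\ge\ev{\cV^P[Y_\eta]}_\Gamma-\eps TS(\Gamma,\Gamma_0)
-\eps\lambda^2L^3 .
\]
\end{lemma}

\begin{proof}
Let $w\ge0$ be the periodic function with $\hat w(k)=\lambda/(k^2+\eta^2)$ for all $k$,
and let $\cN_Q=\dG(Q)\le\Lambda^{-2}\cK$. Including the mode $k=0$ changes
$\ev{\cV[Y_\eta]-\cV^P[Y_\eta]}_\Gamma$ by at most
$\eps^{-2}L^{-3}\ev{\cN\cN_Q}_\Gamma\le C\eps^2\ev{\cK}_\Gamma$. With
$\mathbb P=P\otimes P$, positivity of $w$ gives
$w-\mathbb Pw\mathbb P\ge2\re(1-\mathbb P)w\mathbb P$. So it suffices to bound
\begin{equation}\label{eq.cross}
\iint w(x-y)\bigl\langle b_x^*(b_y^*+2c_y^*)c_yc_x\bigr\rangle_\Gamma\ud x\ud y .
\end{equation}
By a smooth dyadic partition of unity in $k$, write $w=w_0+\sum_qw_q$ with
$q=2^i\lambda^{1/4}$, $i\ge1$. Here $\hat w_0$ is supported in $|k|\le2\lambda^{1/4}$
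and $\hat w_q$ in $q/2\le|k|\le2q$. Moreover $\int|w_0|\le C\eps^{-2}$ and
$\int|w_q|\le C\lambda q^{-2}$.

In the term with $w_0$, both fields at $x$ have momenta in the shell
$||p|-\Lambda|\le2\lambda^{1/4}$. By averaging we can choose $\Lambda$ so that the
expected number of particles in this shell is at most $C\lambda^{1/4}\ev{\cK}_\Gamma$.
The fields at $y$ have momenta at most $2\Lambda$, and hence norm at most
$C\Lambda^{3/2}$. This term is therefore bounded by
$C\eps^{-2}\Lambda^3\lambda^{1/4}\ev{\cK}_\Gamma$.

In the term with $w_q$, the creation operator at $y$ may be restricted to momenta at
most $\Lambda+2q$. It then has norm at most $C(\Lambda+q)^{3/2}$. Split each $c$ into
its parts with $|p|\le K$ and $|p|>K$. The two parts with $|p|\le K$ can occur together
only if $2q\ge\Lambda-K$. By Cauchy--Schwarz the term is bounded by
\[
\frac{C\lambda}{q^2}(\Lambda+q)^{3/2}\ev{\cN_Q}_\Gamma^{1/2}
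\Bigl[\Lambda^{3/2}\ev{\cK}_\Gamma^{1/2}+\one(2q\ge\Lambda-K)K^3L^{3/2}\Bigr].
\]
The sum over $q$ is at most
$C\lambda^{1/2}\Lambda^3\ev{\cK}_\Gamma
+C\lambda K^3\Lambda^{-3/2}\ev{\cK}_\Gamma^{1/2}L^{3/2}$.
Altogether \eqref{eq.cross} is bounded by $C\eps^2(\ev{\cK}_\Gamma+\lambda^2L^3)$. Now
use \eqref{eq.K}.
\end{proof}

\subsection{Localizing the interaction}
It remains to place the interaction in the boxes. As in the sliding method of
\cite{CLY88}, we arrange that the part which is lost is of positive type.

\begin{proof}[Proof of Proposition \ref{prop.cut}]
Let $\Gamma$ and $\Lambda$ be as in Lemma \ref{lem.UV}. We use the small box with
cut-off $\Lambda+1$ and the potential
\[
u=\frac{Y_{2\eta}\,\one(\eta\le|k|\le3\Lambda)}{(1-2\eps)\theta^4g(0)} .
\]
It is admissible and $u\le(1+C\eps)v_\eta$. For $k\in\Z_L$ with $|k|\le2\Lambda$ let
\[
\tilde u(k)=(1-2\eps)\theta^4\ell^{-3}\sum_{k'\in\Z_\ell}u(k')\hat g(k-k'),
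\]
and let $\tilde u=Y_\eta$ for $|k|>2\Lambda$. Then $\tilde u\ge0$ and $\tilde u(0)=0$.
A Taylor expansion and \eqref{eq.g2} show that
\[
\tilde u(k)=\frac{\lambda}{k^2+4\eta^2}
+O\Bigl(\frac{\eps^8\lambda\eta^2}{(k^2+\eta^2)^2}\Bigr)
\qquad\text{for }2\eta\le|k|\le2\Lambda,
\]
and that the right side is an upper bound for $|k|<2\eta$. Consequently
\[
\tilde u\le Y_\eta,\qquad 0\le r:=v-\tilde u\le\frac{C\lambda\eta^2}{k^2(k^2+\eta^2)},
\qquad\|r\|_1\le C\lambda\eta .
\]
Apply \eqref{eq.onsager} to $v-Y_\eta$, then Lemma \ref{lem.UV}, and then
\eqref{eq.onsager} to $Y_\eta-\tilde u$. This gives
\[
\ev{\cV[v]}_\Gamma\ge\bigl\langle\cV^P[\tilde u]-\tfrac12\|r\|_1\cN\bigr\rangle_\Gamma
-\eps TS(\Gamma,\Gamma_0)-\eps\lambda^2L^3 .
\]
We Wick order the operator on the right. Its quadratic part is
$\wick{\dG(-\Sigma+a)}$ with $a$ as in \eqref{eq.fock}. Its constant part is
$\ev{\cV[v]}_{\Gamma_0}-\frac12\sum_kr(k)\Theta(k,0)+O(\lambda^\infty)L^3$, and by
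\eqref{eq.Theta}
\[
L^{-3}\sum_kr(k)\Theta(k,0)\le C\lambda\eta\bigl(T+\eta|\log\lambda|\bigr)\le C\eps\cE .
\]
Hence the functional in \eqref{eq.fL} is at least
\begin{equation}\label{eq.reduced}
(1-2\eps)TS(\Gamma,\Gamma_0)+\ev{\wick{\cV^P[\tilde u]}}_\Gamma-C\eps\cE L^3 .
\end{equation}

Restrict $\Gamma$ to $\fh_{L,\Lambda}$ and apply Lemma \ref{lem.channel} with
$J^*:\fh_{L,\Lambda}\to\bigoplus_j\fh_{\ell,\Lambda+1}$. Let $\omega_j$ be the
restriction of the resulting state to the $j$'th box. The new reference state is
exactly $\bigotimes_j\omega_0$. As in \cite[Section 7.2]{LS24}, subadditivity of the
entropy therefore gives
\[
S(\Gamma,\Gamma_0)\ge\sum_jS(\omega_j,\omega_0).
\]

In Wick-ordered expectations, the field of the $j$'th box at $x\in\Omega_j$ is replaced
by $\theta\sum_y\chi_j(y)c_y$, where $y$ runs over the points of $\T_L$ congruent to
$x$ modulo $\ell$. By \eqref{eq.tail} this equals $\theta\chi_j(x)c_x+O(\lambda^\infty)$
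in norm. Let $\check u(x)=\ell^{-3}\sum_{k\in\Z_\ell}u(k)e^{ikx}$, which is bounded.
Then
\[
\ev{\wick{\cV_\ell[u]}}_{\omega_j}=\frac{\theta^4}2\iint\check u(x-y)
\chi_j(x)^2\chi_j(y)^2\ev{\wick{c_x^*c_xc_y^*c_y}}_\Gamma\ud x\ud y+O(\lambda^\infty),
\]
where \eqref{eq.tail} allowed us to extend the integrals from $\Omega_j$ to $\T_L$.
Since $\Gamma$ is translation invariant, the main term equals
$(1-2\eps)^{-1}(\ell/L)^3\ev{\wick{\cV^P[\tilde u]}}_\Gamma$. Summing over $j$, we see
that \eqref{eq.reduced} is at least $L^3\bigl((1-2\eps)f_\ell[u]-C\eps\cE\bigr)$. Since
$f_\ell[u]\le0$, the claim follows.
\end{proof}

\section{Validity of the ring approximation --- Evaluating
\texorpdfstring{$f_\ell[u]$}{f}}\label{sec.box}

We write the partition function of the small box as a Gaussian average of a
determinant. With overwhelming probability the logarithm of this determinant is a
quadratic form plus a constant, up to $o(1)$. A rough second moment bound controls the
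remaining event. Of the admissibility conditions we use only \eqref{eq.adm}, and only
up to a constant factor. Note that
\begin{equation}\label{eq.sizes}
\beta\preceq\lambda^{-1/2},\qquad\beta\ell^3\cE\preceq1,\qquad
\|u\|_\infty\preceq1,\qquad\|u\|_1\preceq\lambda .
\end{equation}
For operators, $\|\cdot\|_r$ denotes the Schatten norm.

\subsection{A determinant formula}
Let $e_a$ run through the real orthonormal basis of $L^2(\T_\ell)$ formed by the
constant, the cosines and the sines, with wave vectors $|k_a|\le2\Lambda$. Let $w_a$ be
the compression to $\fh_{\ell,\Lambda}$ of multiplication by $u(k_a)^{1/2}e_a$. Then
\[
\wick{\cV_\ell[u]}=\frac12\sum_a\wick{\dG(w_a)^2},\qquad\sum_aw_a^2\le\|u\|_1 .
\]
Let $m=\lceil\lambda^{-C_0}\rceil$ with $C_0$ a large absolute constant, and let
$\tau=\beta/m$. Let $\xi=(\xi_{ja})$, $1\le j\le m$, be independent standard Gaussians.
On $\mathbb C^m\otimes\fh_{\ell,\Lambda}$ define
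\[
\phi=\bigoplus_j\phi_j,\qquad\phi_j=\sqrt\tau\sum_a\xi_{ja}w_a,\qquad
\sG=(1-\mathsf s^{-1}e^{\tau h})^{-1}=\sum_{r=0}^{m-1}\mathsf s^{-r}G(r\tau,\cdot),
\]
where $\mathsf s$ is the antiperiodic shift on $\mathbb C^m$, so that
$\mathsf s^m=-1$. The diagonal blocks of $\sG$ equal $n$. Finally, let
\begin{equation}\label{eq.D}
X=\sG|\sG|^{-1/2}\phi|\sG|^{1/2},\qquad M=\E X^2,\qquad
D=e^{-\frac12\tr M}{\det}_2(1+iX-M),
\end{equation}
where ${\det}_2(1+B)=e^{-\tr B}\det(1+B)$. Note that $X$ is similar to $\sG\phi$.

We also need the system of two species with opposite charges. It is obtained by
replacing $h$ with $h\oplus h$ and $w_a$ with $w_a\oplus(-w_a)$. We call its free energy
$f^\pm_\ell[u]$. The following is a form of the Hubbard--Stratonovich representation;
compare \cite{BSS81}.

\begin{lemma}\label{lem.HS}
We have $\log\E D=-\beta\ell^3f_\ell[u]+o(1)$ and
$\log\E|D|^2=-\beta\ell^3f^\pm_\ell[u]+o(1)$ as $\lambda\to0$.
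\end{lemma}

\begin{proof}
Let $\Sigma_u=\sum_aw_anw_a$ and $t_a=\tr w_an$. By \eqref{eq.wick},
\[
\wick{\cV_\ell[u]}=\frac12\sum_a\bigl[(\dG(w_a)-t_a)^2-\dG(w_a^2)\bigr]
+\dG(\Sigma_u)-\frac12\tr\Sigma_un .
\]
Put $B_j=i\phi_j-\tau\Sigma_u$. The operator induced on Fock space by $1+B$ is
$\bigwedge(1+B)=1+\dG(B)+\frac12(\dG(B)^2-\dG(B^2))+\cdots$, and the $r$'th term has
norm at most $(\|B\|\dim\fh_{\ell,\Lambda})^r/r!$. Since
$\dim\fh_{\ell,\Lambda}\le\lambda^{-2}$, we get
\[
\mathsf W:=e^{\frac\tau2\tr\Sigma_un}\,
\E\Bigl[e^{-i\tr\phi_1n}\textstyle\bigwedge(1+B_1)\Bigr]
=1-\tau\wick{\cV_\ell[u]}+O(\tau^2\lambda^{-C}).
\]
This operator is self-adjoint, by the symmetry $\xi\to-\xi$. Hence
$e^{-\tau\dG(h)/2}\mathsf We^{-\tau\dG(h)/2}=e^{-\tau H'}$, where $H'$ is self-adjoint
and differs from $\dG(h)+\wick{\cV_\ell[u]}$ by $O(\tau\lambda^{-C})$ in norm. For
$C_0$ large it follows that
\[
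-\beta\ell^3f_\ell[u]+o(1)=\log\E\Biggl[e^{\frac\beta2\tr\Sigma_un-i\sum_j\tr\phi_jn}\,
\frac{\det\bigl(1+\prod_je^{-\tau h}(1+B_j)\bigr)}{\det(1+e^{-\beta h})}\Biggr].
\]
With $B=\bigoplus_jB_j$ the numerator equals $\det(1-\mathsf se^{-\tau h}(1+B))$, so
the ratio equals $\det(1+\sG B)$. Since $\E\phi\sG\phi=\tau\Sigma_u$, the operator
$\sG B$ is similar to $iX-M$. Moreover $\tr X=\sum_j\tr\phi_jn$ and
$\tr M=\beta\tr\Sigma_un$. The expression in brackets is therefore $D$.

The operators $\sG$ and $\phi$ commute with complex conjugation in configuration space.
Hence $|D(\xi)|^2=D(\xi)D(-\xi)$, which is the function $D$ of the two-species system.
The same argument gives the second claim.
\end{proof}

\subsection{Expanding the determinant}

\begin{lemma}\label{lem.X}
We have $\E\|X\|_4^4\preceq\beta\ell^3\|u\|_1^2\preceq1$ and
$\E\|X\|_6^6\preceq\lambda^{1/2}$. For every $\xi$,
\begin{equation}\label{eq.lip}
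\|X(\xi)\|_2^2\le C\Lambda\|u\|_\infty|\xi|^2 .
\end{equation}
\end{lemma}

\begin{proof}
The eigenvalues of $\sG$ are $(1-e^{\tau(h_p-i\omega)})^{-1}$ with
$\omega\in\pi T(2\Z+1)$, $-\pi<\tau\omega\le\pi$. They are bounded by
$C/(\tau|h_p-i\omega|)$. Thus $\|\tau\sG\|\le C\beta$, the diagonal blocks of $|\sG|$
are bounded by $C\log m$, and $\|\tau\sG\|_2^2\le C\beta\ell^3\Lambda$ by
\eqref{eq.sumh}.

The self-adjoint matrix $A=|\sG|^{1/2}\phi|\sG|^{1/2}$ has the same singular values as
$X$. As the $\phi_j$ are independent, only the diagonal blocks of $|\sG|$ enter
$\E\phi|\sG|\phi$. Hence $\E A^2\le C\|u\|_1(\log m)\tau|\sG|$. The non-commutative
Khintchine inequality \cite{Buc01} states that
$\E\tr A^{2r}\le(2r-1)!!\tr(\E A^2)^r$ for every centered self-adjoint Gaussian matrix.
With \eqref{eq.sizes} this gives the first two claims.

Next, $\|A\|_2^2\le\tr|\sG|^2\phi^2$. Each diagonal block of $|\sG|^2$ is a
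non-negative Fourier multiplier with trace $\|\sG\|_2^2/m$. The operator $\phi_j$ is
the compression of a function whose squared $L^2$-norm is at most
$\tau\|u\|_\infty\sum_a\xi_{ja}^2$. So
$\|A\|_2^2\le(\beta\ell^3)^{-1}\|\tau\sG\|_2^2\|u\|_\infty|\xi|^2$.
\end{proof}

In particular $\|M\|_2\preceq1$ and $\|M\|_3\preceq\lambda^{1/6}$. Let $X'$ and $X''$
be independent copies of $X$, and define
\[
\mathsf Q=\tfrac12(\tr X^2-\tr M),\qquad\mathsf c=\tfrac14\E\tr XX'XX'.
\]
These produce the ring sum and the exchange term, respectively.

\begin{lemma}\label{lem.Q}
We have $\tr X^2=-\ev{\xi,\mathsf K\xi}$ with $\mathsf K$ real symmetric and
$\|\mathsf K\|_2\preceq1$. Moreover $|\mathsf c|\preceq1$,
$\log\E e^{2\mathsf Q}\preceq1$, and
\[
\log\E e^{\mathsf Q}=\beta\ell^3R_\ell[u]+o(1),\qquad
\mathsf c=\beta\ell^3e_\ell[u]+o(1).
\]
\end{lemma}

\begin{proof}
For $j\ne j'$ the blocks $\sG_{jj'}$ and $\sG_{j'j}$ are $\pm G(r\tau,\cdot)$ and
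$\mp G(\beta-r\tau,\cdot)$, in some order, with $r=|j-j'|$. For $j=j'$ we write
$\tr n\phi_jn\phi_j=-\tr n\phi_j(1-n)\phi_j+\tr n\phi_j^2$. Since
$\Theta_\ell(k,t)=\Theta_\ell(-k,t)=\Theta_\ell(k,\beta-t)$, we obtain
\[
\mathsf K_{ja,j'a'}=\tau\delta_{aa'}u(k_a)\Theta_\ell(k_a,|j-j'|\tau)
-\tau\delta_{jj'}\re\tr nw_aw_{a'} .
\]
The second matrix has Hilbert--Schmidt norm $O(\tau^{1/2}\lambda^{-C})$. The first is
circulant in $j,j'$, with eigenvalues
$u(k_a)\sum_{r\in\Z}\Pi_\ell(k_a,\nu+2\pi r/\tau)\ge0$, and
$\Pi_\ell(k,\nu)\le\lambda^{-C}\nu^{-2}$. Hence, for $C_0$ large, the eigenvalues of
$\mathsf K$ (supplemented by zeros) are within $\ell^2$-distance $\lambda$ of the
numbers $u(k)\Pi_\ell(k,\nu)$. By \eqref{eq.Theta}, \eqref{eq.loglip} and
\eqref{eq.adm},
\[
\sum_{k,\nu}u(k)^2\Pi_\ell(k,\nu)^2\le C\beta\sum_ku(k)^2\min\{T+|k|,1\}
\preceq\beta\ell^3\cE\preceq1 .
\]
The claims on $\mathsf Q$ now follow from
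$\log\E e^{s\mathsf Q}=\frac12\tr F(s\mathsf K)$ for $s=1,2$.

Lemma \ref{lem.X} gives $|\mathsf c|\preceq1$. Explicitly,
\[
\mathsf c=\frac{\tau^2}4\sum_{j,j',a,a'}
\tr\sG_{j'j}w_a\sG_{jj'}w_{a'}\sG_{j'j}w_a\sG_{jj'}w_{a'} .
\]
The four momenta in the trace are $p$, $p+k$, $p+k+l$ and $p+l$, and the spin sum gives
a factor $2$. Up to $O(\tau\lambda^{-C})$, the sum $\tau^2\sum_{j,j'}$ may be replaced
by $\beta\int_0^\beta\ud t$. The two halves of this integral are equal, by the
substitution $(t,p,k,l)\to(\beta-t,p+k,-k,l)$. The result is $\beta\ell^3e_\ell[u]$.
\end{proof}

\begin{lemma}\label{lem.good}
There is an event $\cG$ with $\Pr(\cG^c)\le C\exp(-\lambda^{-1/300}/C)$ on which,
uniformly, $\|iX-M\|\le\frac12$ and $D=\exp(\mathsf Q-\mathsf c+o(1))$.
\end{lemma}

\begin{proof}
If $\|X\|+\|M\|\le\frac12$, expanding $\log{\det}_2$ to fourth order gives
\begin{equation}\label{eq.exp}
\log D=\mathsf Q-\tfrac i3\mathsf P_3+\mathsf P_4
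+O\bigl((\|X\|+\|M\|)(\|X\|_4^4+\|M\|_2^2)\bigr),
\end{equation}
where
\[
\mathsf P_3=\tr X^3-3\tr XM,\qquad
\mathsf P_4=\tr X^2M-\tfrac14\tr X^4-\tfrac12\tr M^2 .
\]
Wick's rule gives $\E\tr X^4=2\tr M^2+4\mathsf c$, so $\E\mathsf P_4=-\mathsf c$. By
the Gaussian Poincar\'e inequality and Lemma \ref{lem.X},
\[
\E|\mathsf P_4+\mathsf c|^2\le C\Lambda\|u\|_\infty\E\|XM+MX-X^3\|_2^2
\preceq\lambda^{1/2}.
\]

The polynomial $\mathsf P_3$ is the component of $\tr X^3$ in the third Wiener chaos.
Hence $\E|\mathsf P_3|^2\le6\E|\tr XX'X''|^2$. Split $X''=X''_<+X''_>$ according to
whether $|k_a|\le\lambda^{1/4}$ or not. The corresponding parts of $u$ satisfy
$\|u_<\|_1\preceq\lambda^{5/4}$ and $\|u_>\|_\infty\preceq\lambda^{1/2}$. We average
first over $X''_>$, respectively over $X$, and use Lemma \ref{lem.X}:
\begin{align*}
\E|\tr XX'X''_>|^2&\le C\Lambda\|u_>\|_\infty\E\|X\|_4^4\preceq\lambda^{1/2},\\
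\E|\tr XX'X''_<|^2&\le C\Lambda\|u\|_\infty
\bigl(\E\|X'\|_4^4\,\E\|X''_<\|_4^4\bigr)^{1/2}\preceq\lambda^{1/4}.
\end{align*}

We use two consequences of hypercontractivity \cite[Theorems 5.10 and 6.7]{Jan97}. A
polynomial $\mathsf P$ of degree at most $6$ in Gaussian variables satisfies
$\|\mathsf P\|_{L^2}\le C\|\mathsf P\|_{L^1}$ and
$\Pr(|\mathsf P|>x\|\mathsf P\|_{L^2})\le C\exp(-x^{1/3}/C)$. Let $\cG$ be the event
that none of $\|X\|_4^4$, $\|X\|_6^6$, $\mathsf P_3$ and $\mathsf P_4+\mathsf c$
exceeds $\lambda^{-1/100}$ times its $L^2$-norm in absolute value. On $\cG$ we have
$\|X\|\le\|X\|_6\preceq\lambda^{49/600}$, so the error in \eqref{eq.exp} is
$\preceq\lambda^{43/600}$. Also $\mathsf P_3=o(1)$ and $\mathsf P_4=-\mathsf c+o(1)$
there.
\end{proof}

\subsection{Large fields}

\begin{lemma}\label{lem.rough}
We have $\log\E|D|^2\preceq1$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem.HS} we must show $-\beta\ell^3f_\ell^\pm[u]\preceq1$. Write
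$u=u_1+u_2$ with $u_1=u\one(|k|\le\eps^{-20}\lambda^{1/2})$. Since $f_\ell^\pm$ is
concave, it suffices to treat $2u_1$ and $2u_2$ separately.

For $2u_1$ we apply \eqref{eq.wick} to each $w_a\oplus(-w_a)$ and drop the square. By
\eqref{eq.Theta} and \eqref{eq.loglip}, the constants contribute at most
$C\beta\sum_ku_1(k)(T+|k|)\preceq1$. The quadratic terms add up to
$\wick{\dG(a)}$ with a multiplier $|a|\le C\|u_1\|_1\preceq\lambda^{3/2}$. By
\eqref{eq.onebody} their contribution is $\preceq\beta\ell^3\lambda^3\le1$.

For $2u_2$ we return to the determinant, now formed with this potential. We have
$\|u_2\|_\infty\le\eps^{20}$, so \eqref{eq.lip} gives $\|X(\zeta)\|_2\le\eps|\zeta|$
for all $\zeta$. By Lemmas \ref{lem.X}--\ref{lem.good} and Markov's inequality there is
a set $\cG'\subset\cG$ with $\Pr(\cG')\ge\frac12$ on which $\log|D|$,
$|\mathsf K\xi|$ and $\|X\|_4$ are all $\preceq1$. For $\xi\in\cG'$ put
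$B=iX(\xi)-M$. For any $\zeta$,
\[
D(\xi+\zeta)=D(\xi)\,{\det}_2\bigl(1+i(1+B)^{-1}X(\zeta)\bigr)
\exp\bigl(i\tr[(-B+(1+B)^{-1}B^2)X(\zeta)]\bigr).
\]
Now use $|{\det}_2(1+B')|\le\exp(\frac12\|B'\|_2^2)$, $\|(1+B)^{-1}\|\le2$,
$\|M\|_2+\|B^2\|_2\preceq1$ and $\tr X(\xi)X(\zeta)=-\ev{\mathsf K\xi,\zeta}$. We get
\[
\log|D(\xi+\zeta)|\le\eps^{-C}(1+|\zeta|)+2\eps^2|\zeta|^2
\le\eps^{-C'}+\tfrac18|\zeta|^2 .
\]
The standard Gaussian measure satisfies
$\E\exp(\frac14\dist(\xi,\cG')^2)\le1/\Pr(\cG')$, see \cite{Mau91}. Hence
$\E|D|^2\le2\exp(2\eps^{-C'})$.
\end{proof}

\subsection{Combining the parts}

\begin{proof}[Proof of Proposition \ref{prop.box}]
By Cauchy--Schwarz and Lemmas \ref{lem.Q}--\ref{lem.rough},
\[
\E\bigl[(e^{\mathsf c}|D|+e^{\mathsf Q})\one_{\cG^c}\bigr]
\le\exp\bigl(\eps^{-C}-\lambda^{-1/300}/C\bigr)=o(1).
\]
The variable $\mathsf Q$ is real and has mean zero, so $\E e^{\mathsf Q}\ge1$. By
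Lemma \ref{lem.good} we conclude that
$e^{\mathsf c}\,\E D=(1+o(1))\E e^{\mathsf Q}$. Lemmas \ref{lem.HS} and \ref{lem.Q}
then give $\beta\ell^3(f_\ell[u]+R_\ell[u]-e_\ell[u])=o(1)$.
\end{proof}

\section{Low temperatures --- Gell-Mann's formula}\label{sec.lowT}

\begin{proof}[Proof of Theorem \ref{thm.GM}]
Write $\Delta$ for the value of a quantity at temperature $T$ minus its value at $T=0$.
Put
\[
\kappa^2=\frac\lambda{2\pi^2},\qquad U=\frac{\lambda T^2}{96\pi^2},\qquad
k_1=\lambda^{2/5}.
\]
Call a term negligible if it is $O(\lambda^{21/10}+\lambda^{1/2}T^3)$. Such terms, and
the error in \eqref{eq.main}, fit into the error of \eqref{eq.lowT}. We write $\simeq$
for equality up to negligible terms. The Sommerfeld expansion gives
\begin{equation}\label{eq.l0}
\Delta(\psi_0-\sigma\rho_0)\simeq\frac{T^2}{12}-U .
\end{equation}

Summing \eqref{eq.lind} over $\nu$ gives
$\Theta(k,0)=\frac1{2\pi^2}\int_0^\infty\bar n_k(z)kz\coth(\beta kz)\ud z$. We split
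this as $\Theta_1+\Theta_2$, with
\[
\Theta_1(k)=\int\Pi(k,\nu)\frac{\ud\nu}{2\pi},\qquad
\Theta_2(k)=\frac1{4\pi^2k}\int_0^\infty\bar n_k\Bigl(\frac\omega{2k}\Bigr)
\frac{\omega\ud\omega}{e^{\beta\omega}-1}.
\]
Let $\int_<$ and $\int_>$ denote integration with respect to $\db k$ over $|k|<k_1$ and
$|k|>k_1$. Since $\psi_{\mathrm x}=\frac12\int v(k)(\rho_0-\Theta(k,0))\db k$, we have
\begin{equation}\label{eq.five}
\begin{aligned}
\psi_{\mathrm x}+\psi_\ring={}&\frac12\int v(\rho_0-\Theta_1)\db k
-\frac12\int_>v\Theta_2+\frac T2\sum_\nu\int_>F(v\Pi)\\
&+\frac12\int_<v\Theta_1-\frac T2\sum_\nu\int_<\log(1+v\Pi).
\end{aligned}
\end{equation}

\emph{The first term} is linear in $n$. For $n=\one(p^2<\mu')$ it is Dirac's exchange
term $\lambda(\mu')_+^2/16\pi^4$. The function $n$ is the average of these step
functions over a logistic distribution of $\mu'$ with mean $1$ and variance
$\pi^2T^2/3$. So
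\begin{equation}\label{eq.l1}
\Delta\,\frac12\int v(\rho_0-\Theta_1)\db k\simeq2U .
\end{equation}

\emph{The second term.} By \eqref{eq.sandwich}, the integral
$\int_{k_1}^\infty\bar n_k(\omega/2k)\ud k/k$ equals $\log(2/k_1)+O(\omega+T)$ for
$\omega\le k_1$. It is $O(|\log\lambda|+\omega)$ for all $\omega$. Since
$\beta k_1\ge\lambda^{-1/10}$, we get
\begin{equation}\label{eq.l2}
\frac12\int_>v\Theta_2\simeq\frac\lambda{16\pi^4}\cdot\frac{\pi^2T^2}6\log\frac2{k_1}
=U\log\frac2{k_1}.
\end{equation}
At $T=0$ this term vanishes.

\emph{The third term.} By \eqref{eq.lind} and Cauchy--Schwarz,
\[
|\Delta\Pi(k,\nu)|\le\int_0^\infty|n(y)-\one(y<1)|\,\frac yk
\log\Bigl|\frac{2y+k}{2y-k}\Bigr|\ud y\le CT^{1/2}.
\]
If a non-negative function decreases in $|\nu|$, then $T\sum_\nu$ and
$\int\ud\nu/2\pi$ of it differ by at most $T$ times its value at $0$. In particular the
bound on $T\sum_\nu\Pi$ in \eqref{eq.Theta} also holds for the zero-temperature
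Lindhard function. As $|F(x)-F(y)|\le|x-y|(x+y)$, replacing $\Pi$ by that function
costs $CT^{1/2}\lambda^2|\log\lambda|$. Replacing next the sum by the integral costs
$CT\int_>v^2\le CT\lambda^2/k_1$. Both errors are negligible.

\emph{The last two terms.} Let $\ell_0(s)=1-s\arctan(1/s)=\int_0^1z^2(z^2+s^2)^{-1}\ud z$.
For $k\le k_1$, \eqref{eq.sandwich} gives
$\int(1+z^2)|\bar n_k(z)-\one(z<1)|\ud z\le Ck_1$. Also
$z^2/(z^2+s^2)\le(1+z^2)/(1+s^2)$ and $\ell_0(s)\ge\frac13(1+s^2)^{-1}$. Hence
\[
v(k)\Pi(k,\nu)=(1+O(k_1))\frac{\kappa^2}{k^2}\,\ell_0\Bigl(\frac{|\nu|}{2k}\Bigr),
\]
uniformly in $\nu$, both at temperature $T$ and at zero temperature. By
\eqref{eq.Theta} both terms are $O(\lambda k_1^2)$, so the factor $1+O(k_1)$ has a
negligible effect. Thus the change of the fourth term is negligible.

For the fifth, let $g_k(s)=\log(1+\kappa^2k^{-2}\ell_0(s))$. We have
$\ell_0'(0)=-\pi/2$ and $|\ell_0^{(r)}(s)|\le C(1+s)^{-r}\ell_0(s)$ for $r\le3$. The
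Euler--Maclaurin formula with step $b=\pi T/k$ gives
\[
\sum_{j\in\Z}g_k(b|j|)-\frac2b\int_0^\infty g_k
=-\frac b6g_k'(0)+O\Bigl(b^2\int_0^\infty|g_k'''|\Bigr)
=\frac{\kappa^2}{k^2+\kappa^2}\Bigl(\frac{\pi b}{12}+O(b^2)\Bigr).
\]
We multiply by $Tk^2/4\pi^2$ and integrate over $0<k<k_1$:
\begin{equation}\label{eq.l3}
\Delta\,\frac T2\sum_\nu\int_<\log(1+v\Pi)
\simeq\frac{\kappa^2T^2}{48}\int_0^{k_1}\frac{k\ud k}{k^2+\kappa^2}
\simeq U\log\frac{k_1}\kappa .
\end{equation}

Theorem \ref{thm.main} and \eqref{eq.l0}--\eqref{eq.l3} show that $\psi-\psi_*$ equals
$T^2/12+U(1-\log(2/\kappa))$ up to the stated error. This is \eqref{eq.lowT}.
\end{proof}

\appendix
\section{Bounding Riemann sums}\label{sec.sums}

\begin{proof}[Proof of Proposition \ref{prop.sums}]
\emph{The ring sum.} From $F(x)\le\min\{x,x^2\}$, $\Pi\le C$ and \eqref{eq.Theta},
\[
\psi_\ring\le C\int\min\{v,v^2\}\min\{T+|k|,1\}\ud k\le C|\log\lambda|\cE .
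\]
The region $|k|\le2\eta$ contributes at most $C\lambda\eta(T+\eta)\le C\eps\cE$.

Let $[k]$ be the point of $\Z_\ell$ closest to $k\in\R^3$, and let $\psi'_\ring$ be the
part of $\psi_\ring$ with $|[k]|\ge\eta$. Since $(F')^2\le2F$, the function $\sqrt F$
is Lipschitz. The triangle inequality and Parseval's identity give
\[
\bigl|R_\ell[v_\eta]^{1/2}-(\psi_\ring')^{1/2}\bigr|^2
\le C\int_{|[k]|\ge\eta}\int_0^\beta
\bigl|v([k])\Theta_\ell([k],t)-v(k)\Theta(k,t)\bigr|^2\ud t\ud k .
\]
For $|k|\le\Lambda/2$, the momentum cut-off only removes terms in which both momenta
exceed $\Lambda/3$. These contribute $O(\lambda^\infty)$ to $\Theta$. By
\eqref{eq.loglip} the difference is then at most
$v(k)(C\eps^5\Theta+O(\lambda^\infty))$. For $|k|>\Lambda/2$ it is at most
$Cv\Theta$. By \eqref{eq.Theta} the right side is bounded by
\[
C\eps^{10}\lambda^2\bigl(T/\eta+|\log\lambda|\bigr)+C\lambda^2/\Lambda\le C\eps^2\cE .
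\]
This proves the claim on $R_\ell[v_\eta]$.

\emph{The exchange term.} Put $r=p$, $r'=p+k+l$, $q=p+k$ and $q'=p+l$. For
$0\le t\le\beta/2$ we have
\[
G(t,p)\le e^{-t|h_p|/2-\beta(h_p)_+/4},\qquad
G(\beta-t,p)\le e^{-t|h_p|/2-\beta(h_p)_-/4},
\]
and therefore
\begin{equation}\label{eq.I}
I\le\frac{Ce^{-(|r|^2+|r'|^2)/8}}{T+|h_r|+|h_{r'}|+|h_q|+|h_{q'}|}.
\end{equation}
By \eqref{eq.I}, \eqref{eq.sumh} and \eqref{eq.adm}, the terms of $e_\ell[u]$ with
$\min\{|k|,|l|\}\le\lambda^{1/4}$ add up to $\preceq\lambda^{9/4}$. In the other terms
we replace $u$ by $v$ and, using \eqref{eq.loglip}, the sum by the integral over the
corresponding lattice cells. The relative error is $O(\eps)$.

By \eqref{eq.I}, the integrand $v(k)v(l)I$ and its zero-temperature counterpart are
dominated by
\[
\frac{C\lambda^2e^{-(|r|^2+|r'|^2)/8}}{|q-r|^2|q-r'|^2\,|h_rh_{r'}h_q|^{1/3}} .
\]
For $s,s'\ge0$ with $s+s'<1$ we have
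$\int e^{-|r|^2/9}|q-r|^{-2-s}|h_r|^{-s'}\ud r\le C(1+|q|)^{-2}$. Hence this majorant
has integral $O(\lambda^2)$ in $(r,r',q)$, even after multiplication by any one of
\[
|k|^{-1/2},\quad|l|^{-1/2},\quad|h_r|^{-1/2},\quad|h_{r'}|^{-1/2},\quad|h_q|^{-1/2},
\quad|r|+|r'|+|q| .
\]
The roles of $q$ and $q'$ are symmetric. It follows that the three regions
\begin{gather*}
\min\{|k|,|l|\}\le2\lambda^{1/4},\qquad\max\{|r|,|r'|,|q|,|q'|\}\ge\Lambda-1,\\
\min\{|h_r|,|h_{r'}|,|h_q|,|h_{q'}|\}\le T^{1/2}
\end{gather*}
contribute at most $C\lambda^2(\lambda^{1/8}+\Lambda^{-1}+T^{1/4})$ in total. Outside
the last region, $v(k)v(l)I$ differs from the integrand of $e_\ex$ by at most
$C\exp(-T^{-1/2}/8)$ times the majorant. Here we used
$h_q+h_{q'}-h_r-h_{r'}=-2k\cdot l$. We conclude that
$|e_\ell[u]-e_\ex|\le C(\eps+T^{1/4})\lambda^2$. Finally,
$T^{1/4}\lambda^2\le\lambda^{1/8}\cE$.
\end{proof}

\end{document}
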